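\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{assumptions}{Assumptions}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Gg}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\qtx}[1]{\quad\text{#1}\quad}

\begin{document}

\title{The Asymptotic Speed for Random Schr\"odinger Operators on Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Anderson model $H=\Delta+V$ on a Cayley graph of a non-elementary hyperbolic group, such as a tiling of the hyperbolic plane by squares. The single-site distribution has a bounded density with compact support, and the strength of the disorder is arbitrary. We prove a law of large numbers for wave packets: without any time averaging, the distance traveled divided by the time converges to $v(H)$, where $v$ is a non-random function of the energy. The speed $v$ is strictly positive on the absolutely continuous spectrum and vanishes on the singular spectrum.
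\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2010).} Primary 82B44; Secondary 47B80, 60H25, 20F67.

\medskip\noindent\textbf{Keywords.} Random Schr\"odinger operators, Anderson model, spreading of wave packets, asymptotic speed, hyperbolic lattices.

\section{Introduction}

Let $\Gamma$ be a group with identity $o$ and a finite symmetric set of generators $S\not\ni o$. Its Cayley graph has the edges $\{x,xs\}$, with $x\in\Gamma$ and $s\in S$. We write $d(x,y)$ for the graph distance, $|x|=d(o,x)$, and $|X|$ for the operator of multiplication by $|x|$. The Anderson model is the random operator on $\ell^2(\Gamma)$ given by
\begin{equation}
(Hu)(x)=\sum_{s\in S}u(xs)+V_x\,u(x),
\end{equation}
where the $V_x$ are independent identically distributed random variables on a probability space $(\Omega,\PP)$. The disorder parameter is included in their distribution.

The group is hyperbolic if the geodesic triangles of its Cayley graph are uniformly thin, and non-elementary if it has no cyclic subgroup of finite index. The Bethe lattice is an example, and so is its product with the Cayley graph of a finite group, which is a Bethe strip. The examples of main interest here have loops of all sizes. For instance, for $q\ge5$ the tiling of the hyperbolic plane with $q$ squares at each vertex is the Cayley graph of
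\[
\langle s_1,\dots,s_q \mid s_i^2,\ (s_is_{i+1})^2,\ i\in\ZZ/q\ZZ\rangle .
\]
Hyperbolic lattices have been built in the laboratory \cite{KFH}.

On the Bethe lattice, Klein proved the existence of absolutely continuous spectrum at small disorder \cite{K1}, and he showed that wave packets then spread ballistically \cite{K2}. Klein and Sadel extended both results to the Bethe strip \cite{KS1,KS2}. Aizenman and Warzel proved that on regular trees absolutely continuous spectrum implies ballistic transport at any disorder \cite{AW}. These dynamical results are lower bounds on time averages. They do not show that the wave packet has a speed, and their proofs depend on the recursion for the Green's function of a tree.

Absolutely continuous spectrum has recently been obtained beyond trees: by Becker and Oltman on a hyperbolic square lattice \cite{BO}, and on $\ZZ^d$, $d\ge3$, in \cite{OAI}. This raises the question of how a wave packet moves on a hyperbolic lattice. The general lower bound of Guarneri \cite{G} counts visited sites, so on a graph of exponential growth it gives only a distance of order $\log t$. For random walks on groups the speed exists by the subadditive ergodic theorem, but that argument needs trajectories. For quantum dynamics the model result is the existence of an asymptotic velocity for periodic operators \cite{AK}, which rests on Bloch theory. In this paper we prove that the speed exists on every non-elementary hyperbolic group, and we determine when it is positive.

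Throughout we make the following assumptions.

\begin{assumptions} $ $
\begin{enumerate}[\upshape (I)]
\item $\Gamma$ is a non-elementary hyperbolic group.
\item The common distribution of the $V_x$ has a bounded density $\varrho$ with compact support.
\end{enumerate}
\end{assumptions}

Let $G(z)=(H-z)^{-1}$, with kernel $G(x,y;z)$. The density of states $N(B)=\E\langle\delta_o,1_B(H)\delta_o\rangle$ has a bounded density $N'$ by Wegner's estimate \cite{W}. By a theorem of Jak\v si\'c and Last \cite[Corollaries 1.1.1 and 1.1.3]{JL}, there is a non-random bounded Borel set $\Aa\subset\RR$ with the following two properties. Almost surely, for every $x$,
\begin{equation}\label{eq-A}
\{E:\im G(x,x;E+i0)>0\}=\Aa\qtx{up to a set of Lebesgue measure zero;}
\end{equation}
and almost surely $1_\Aa(H)$ is the projection onto the absolutely continuous subspace of $H$. We write $\psi_t=e^{-itH}\delta_o$.

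\begin{theorem}\label{th-main}
There is a non-random Borel function $v:\RR\to[0,|S|]$, with $v>0$ on $\Aa$ and $v=0$ outside $\Aa$, such that
\begin{equation}\label{eq-main}
\lim_{t\to\infty}\E\,\Big\|\Big(\frac{|X|}{t}-v(H)\Big)\psi_t\Big\|^2=0 .
\end{equation}
Consequently, for every $\psi\in\ell^2(\Gamma)$ and every bounded continuous function $f$,
\begin{equation}\label{eq-main2}
\lim_{t\to\infty}\E\,\big\|e^{itH}f(|X|/t)\,e^{-itH}\psi-f(v(H))\psi\big\|^2=0,
\end{equation}
and for every $p>0$
\begin{equation}\label{eq-main3}
\lim_{t\to\infty}\frac1{t^p}\,\E\sum_{x\in\Gamma}|x|^p\,|\psi_t(x)|^2=\int v(E)^p\,N(dE).
\end{equation}
The last limit is positive if and only if $H$ has absolutely continuous spectrum.
\end{theorem}

Thus the whole absolutely continuous part of any wave packet is ballistic, and at each energy it moves with one definite speed. In particular, for densities satisfying (II), the limits \eqref{eq-main3} are positive in the regimes treated in \cite{K1} and \cite{BO}. We do not prove the existence of absolutely continuous spectrum here, and the convergence we obtain is in mean square rather than almost sure.

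As in \cite{K2,KS2}, we first restate the problem in terms of the Green's function. For $E\in\RR$ and $\eta>0$ we write $G_\eta=G(E+i\eta)$.

\begin{theorem}\label{th-green}
There is a function $v$ as in Theorem~\ref{th-main} such that
\begin{equation}\label{eq-green}
\lim_{\eta\downarrow0}\ \eta^3\int_{\RR}\E\,\big\|\big(|X|+iv(E)G_\eta\big)G_\eta\delta_o\big\|^2\,dE=0 .
\end{equation}
In particular, in $L^1(dE)$,
\begin{equation}\label{eq-eta3}
\lim_{\eta\downarrow0}\ \eta^3\sum_{x\in\Gamma}|x|^2\,\E|G(o,x;E+i\eta)|^2=\tfrac{\pi}{2}\,v(E)^2N'(E).
\end{equation}
\end{theorem}

The quantity in \eqref{eq-eta3} is the one that is bounded from below in \cite[Theorem 1.2]{KS2}. Equation \eqref{eq-eta3} follows from \eqref{eq-green} because $\eta^3\E\|G_\eta^2\delta_o\|^2\to\frac\pi2N'(E)$ in $L^1(dE)$.

Let us deduce Theorem~\ref{th-main} from Theorem~\ref{th-green}. The radial current
\begin{equation}
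J=i[H,|X|]
\end{equation}
is non-random, and $\|J\|\le|S|$. Conjugating $H$ by $e^{|X|}$ gives the usual ballistic upper bound
\begin{equation}\label{eq-ball}
\|e^{|X|}\psi_t\|\le e^{C|t|},\qtx{and hence}\||X|^p\psi_t\|\le C_p(1+|t|)^p .
\end{equation}
Since $N'$ is bounded and translations are continuous on $L^2(\RR)$,
\[
\eta^3\int\E\|(v(H)-v(E))G_\eta^2\delta_o\|^2dE
=\iint\frac{\eta^3|v(E')-v(E)|^2}{((E'-E)^2+\eta^2)^2}\,N(dE')\,dE\longrightarrow0 .
\]
So we may replace $v(E)$ by $v(H)$ in \eqref{eq-green}. Plancherel's theorem then gives
\[
\eta^3\int_0^\infty e^{-2\eta t}R(t)^2\,dt\to0,\qtx{where}R(t)^2=\E\|(|X|-tv(H))\psi_t\|^2 .
\]
The function $R$ is Lipschitz, because
\[
e^{itH}(|X|-tv(H))\psi_t=\int_0^te^{isH}(J-v(H))\psi_s\,ds .
\]
It follows that $R(t)=o(t)$, which is \eqref{eq-main}. By translation, $e^{itH}|X|e^{-itH}/t\to v(H)$ in mean square on every $\delta_x$. Along subsequences this gives almost sure convergence on a core for $v(H)$, hence strong resolvent convergence, and \eqref{eq-main2} follows. Finally, \eqref{eq-main3} follows from \eqref{eq-main2} and \eqref{eq-ball}.

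Like \cite{K2,KS2}, we rely on the Ward identity. There the averages $\E|G|^2$ are expressed through the powers of a symmetric transfer operator. The Ward identity supplies a vector, built from $\im G$, which this operator fixes up to an error of order $\eta$, and this vector is responsible for the growth $\eta^{-3}$. On a graph with loops there is no such transfer operator, but the two ingredients have analogues. The waves $\sqrt\eta\,G_\eta\delta_y$ are stationary up to a small error, and the Ward identity fixes their total intensity at each site. The symmetry resembles the freedom to exchange the source $y$ with the point of observation. For a lower bound it is enough that a stationary vector exists. To get a limit we show that the stationary part of the radial current is a scalar multiple of it. The mean ergodic theorem says that the past and future time averages of the current agree. When the potential at one site is varied, these two averages have poles in opposite half-planes, and comparing them produces the scalar.

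Several other ideas are borrowed. The use of horofunctions to obtain a drift is modeled on the work of Karlsson and Ledrappier on random walks \cite{KL}. The measures on geodesics in Section~\ref{sec-escape} imitate those of Kaimanovich \cite{Ka}. Lemma~\ref{lem-types} is a finiteness argument of the kind used by Ozawa \cite{O}. The positivity of the speed comes, as in \cite{AW}, from a linear bound on the sum of $|G|^2$ over a ball.

Section~\ref{sec-tools} collects the geometric and spectral tools. In Section~\ref{sec-escape} we show that the wave does not concentrate on a single direction at infinity, and we deduce that it leaves balls at a linear rate; see Propositions~\ref{prop-atoms} and~\ref{prop-dwell}. In Section~\ref{sec-current} we compute the time average of the radial current; see Proposition~\ref{prop-current}. The proof of Theorem~\ref{th-green} is completed in Section~\ref{sec-proof}.

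\section{Geometric and spectral tools}\label{sec-tools}

\subsection{Hyperbolic geometry}

We refer to \cite[Chapter III.H]{BH} for background. We write $[x,y]$ for a geodesic, $B(x,r)$ for a closed ball, and
\[
(y|y')_x=\tfrac12\big(d(x,y)+d(x,y')-d(y,y')\big),\qquad (y|y')=(y|y')_o .
\]
By hyperbolicity there is an integer $D$ with the following property.
\begin{itemize}
\item[(T)] The vertices of $[x,y]$ and $[x,y']$ at the same distance $j\le(y|y')_x$ from $x$ are at most $D$ apart.
\end{itemize}
Applying (T) at $y$, we see that a vertex of $[x,y]$ at distance at least $(y|y')_x$ from $x$ lies within $D$ of every geodesic $[y,y']$. The Gromov boundary is denoted by $\partial\Gamma$. Since $\Gamma$ is non-elementary, it preserves no probability measure on $\partial\Gamma$.

We identify $y\in\Gamma$ with the function $h_y(x)=d(y,x)-|y|$. Let $\Hh$ be the closure of these functions in $\ZZ^\Gamma$. It is a compact metrizable space on which $\Gamma$ acts, with $\gamma h_y=h_{\gamma y}$. The points of $\Gamma$ are isolated in $\Hh$, and we set $\partial\Hh=\Hh\setminus\Gamma$.

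Fix an ordering of $S$. For $h\in\Hh$ and $x\in\Gamma$ with $h\ne h_x$, let $p_h(x)=xs$, where $s$ is the first generator with $h(xs)=h(x)-1$. Then $p_h(x)$ is locally constant in $h$, and $p_{\gamma h}(\gamma x)=\gamma p_h(x)$. The iterates of $p_{h_y}$ trace a geodesic to $y$. If $h\in\partial\Hh$, every path along which $h$ decreases at unit speed is a geodesic ray, and all these rays converge to one point $\pi(h)\in\partial\Gamma$. The map $\pi$ is continuous and equivariant \cite{CP}.

We need two standard finiteness properties:
\begin{itemize}
\item[(F1)] A family of disjoint geodesic rays converging to the same $\xi\in\partial\Gamma$ is finite.
\item[(F2)] The fibers of $\pi$ are finite.
\end{itemize}
To see them, take a ray $(a_n)$ from $o$ to $\xi$ and a finite set $K\subset\Gamma$. For large $n$, all geodesics from $K$ to $\xi$, or to points close enough to $\xi$, meet a ball $B_n$ of fixed radius around $a_n$. This gives (F1). It also shows that for $h\in\pi^{-1}(\xi)$ the restriction $h|_K$ is determined by $h|_{B_n}$ modulo constants. There are boundedly many possibilities for the latter, and (F2) follows.

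For $a\in\Gamma$ we define the shadow
\begin{equation}
U_a=\{h\in\Hh:h(a)=-|a|\}.
\end{equation}
This set is open and closed. It contains $y$ exactly when $a$ lies on some geodesic $[o,y]$. If $b\in[o,a]$, then $U_a\subset U_b$.

We will compare $h_y$ with $|X|$ by means of the decomposition
\begin{equation}\label{eq-theta}
h_y(x)=|x|-2\sum_{n\ge0}\theta_n^y(x),\qquad\theta_n^y(x)=\min\big\{1,\max\{0,(x|y)-n\}\big\}.
\end{equation}
Let $\Theta_n$ be the set of non-zero functions among the $\theta_n^y$, $y\in\Gamma$.

\begin{lemma}\label{lem-types}
There is a constant $C$ such that the following holds for all $n$.
\begin{enumerate}[\upshape (i)]
\item At most $C$ members of $\Theta_n$ are non-zero at a given $x$, and none is if $|x|\le n$.
\item For $\theta\in\Theta_n$, the set $\{y:\theta_n^y=\theta\}$ is covered by at most $C$ shadows $U_a$ with $|a|=n$.
\end{enumerate}
\end{lemma}

\begin{proof}
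If $\theta_n^y(x)>0$, then $|x|,|y|>n$. By (T), the vertex $a\in[o,y]$ with $|a|=n$ is within $D$ of the corresponding vertex of $[o,x]$. So for given $x$ there are boundedly many possible $a$. This proves (ii).

Given $a$, there are boundedly many possibilities for the restriction of $h_y$ to $B=B(a,2D+1)$. To prove (i) it therefore suffices to show that this restriction determines $\theta^y_n$. For any $x$ let $P=(x|y)$ and
\[
\widetilde P=\tfrac12\Big(|x|-\min_{b\in B}\big(h_y(b)+d(b,x)\big)\Big).
\]
Then $\widetilde P\le P$, with equality if a geodesic $[x,y]$ meets $B$. This is the case when $n<P\le n+D+1$. If $P>n+D+1$, take $b\in[o,y]$ with $|b|=n+D+1$. Then $h_y(b)=-|b|$ and $d(b,x)\le|x|-|b|+D$, so $\widetilde P\ge n+1$. In all cases $\theta_n^y(x)=\min\{1,\max\{0,\widetilde P-n\}\}$.
\end{proof}

\subsection{The Ward identity and one-site formulas}

Inner products are antilinear in the first argument, and $0<\eta\le1$. We set
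\begin{equation}
\phi^y=\sqrt\eta\,G_\eta\delta_y,\qquad\phi=\phi^o,\qquad Y_\eta=\im G_\eta .
\end{equation}
The kernel of $G_\eta$ is symmetric, so the kernel of $Y_\eta$ is real and symmetric. The Ward identity $Y_\eta=\eta G_\eta G_\eta^*$ reads
\begin{equation}\label{eq-ward}
\sum_{y}\phi^y(x)\overline{\phi^y(x')}=Y_\eta(x,x').
\end{equation}
We write $Y(x,x')$ for the limit as $\eta\downarrow0$, which exists almost surely for almost every $E$.

If a function $F(V,x,y)\ge0$ is invariant under simultaneous left translation of its three arguments, then
\begin{equation}\label{eq-mtp}
\E\sum_xF(V,x,o)=\E\sum_yF(V,o,y).
\end{equation}
This is the mass transport principle \cite{BLPS}. It is how we exchange the source and the point of observation.

Fix a site $x$, and define $\Sigma_\eta$ and $\kappa_\eta\in\ell^2(\Gamma)$ by
\begin{equation}\label{eq-kappa}
G_\eta(x,x)=\frac1{V_x-\Sigma_\eta},\qquad G_\eta\delta_x=\frac{\kappa_\eta}{V_x-\Sigma_\eta}.
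\end{equation}
By the Schur complement formula, $\Sigma_\eta$ and $\kappa_\eta$ do not depend on $V_x$, and
\begin{equation}\label{eq-schur}
G_\eta(y,y')=\widehat G_\eta(y,y')+\frac{\kappa_\eta(y)\kappa_\eta(y')}{V_x-\Sigma_\eta},\qquad\im\Sigma_\eta=\eta\|\kappa_\eta\|^2 .
\end{equation}
Here $\widehat G_\eta$ is the Green's function with the site $x$ removed, extended by zero. Unless we say otherwise, $x=o$. If $\Gg$ is an event that does not depend on $V_x$, integration over $V_x$ gives
\begin{equation}\label{eq-wegner}
\E\big(1_\Gg\,Y_\eta(x,x)\big)\le\pi\|\varrho\|_\infty\,\PP(\Gg).
\end{equation}

Let $\MM$ be the product of Lebesgue measure and $\PP$ on $\Aa\times\Omega$. It is a finite measure, and until Section~\ref{sec-proof} we assume that it is not zero. For families of measurable functions on $\Aa\times\Omega$ we write $Z=O(Z')$ if $\MM\{|Z|>R|Z'|\}\to0$ as $R\to\infty$, uniformly in the parameters.

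By \eqref{eq-A}, $\Sigma_\eta$ converges $\MM$-almost everywhere to a finite limit with positive imaginary part. Hence
\begin{equation}\label{eq-tight}
\Sigma_\eta=O(1)\qtx{and}1/\im\Sigma_\eta=O(1).
\end{equation}
Since $Y_\eta(x,x)\le1/\im\Sigma_\eta$, it follows from \eqref{eq-wegner} that the functions $Y_\eta(x,x)$ are uniformly integrable with respect to $\MM$.

If $x'$ is a neighbor of $x$, then $G(x,x';z)=-z^{-2}+O(|z|^{-3})$ at infinity. So $G(x,x';\cdot)$ is a non-zero difference of Herglotz functions, and its boundary values are non-zero almost everywhere. Therefore
\begin{equation}\label{eq-neighbor}
\lim_{\eta\downarrow0}\kappa_\eta(x')\ne0\qtx{and}Y(x,x')\ne0\qquad\MM\text{-almost everywhere}.
\end{equation}
The second statement follows from the first and \eqref{eq-kappa}, because $Y(x,x')$ can then vanish for at most one value of $V_x$.

The next lemma allows us to give the potential a complex value.

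\begin{lemma}\label{lem-poly}
Let $P$ be a polynomial of degree at most two with values in a Hilbert space, whose coefficients depend measurably on $E$ and $(V_y)_{y\ne x}$. If $\zeta=O(1)$ is complex valued, then $\|P(\zeta)\|=O(\|P(V_x)\|)$, uniformly in $P$.
\end{lemma}

\begin{proof}
Let $c$ be the largest norm of a coefficient, so that $\|P(\zeta)\|=O(c)$. Applying a linear functional of norm one, we get a scalar quadratic polynomial whose largest coefficient has modulus $c$. The set of points of $\supp\varrho$ where its modulus is less than $rc$ has Lebesgue measure at most $C\sqrt r$. Since $\varrho$ is bounded, $c=O(\|P(V_x)\|)$.
\end{proof}

We will need to pair $\kappa_\eps$ with $\kappa_\eta$ when $\eta$ is much smaller than $\eps$. The Cauchy--Schwarz inequality is useless for this, since $\|\kappa_\eta\|\to\infty$. The following bound does not depend on $\eta$.

\begin{lemma}\label{lem-overlap}
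Let $f_j$ be non-random real functions on $\Gamma$ with $\sum_jf_j^2\le F^2$, where $F$ is polynomially bounded in $|x|$. Then, uniformly in $\eps,\eta\in(0,1]$ and in the functions,
\begin{equation}
\sum_j|\langle\kappa_\eps,f_j\kappa_\eta\rangle|^2=O\big(I_\eps(F)\big),\qquad I_\eps(F)=\frac1\eps\int_0^\infty e^{-\eps t}\,\E\|F\psi_t\|^2\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Consider the affine functions
\[
P_j(\zeta)=\tfrac1{2i}\Big((\zeta-\overline{\Sigma_\eta})\langle f_j\kappa_\eps,\kappa_\eta\rangle-(\zeta-\Sigma_\eta)\langle f_j\kappa_\eps,\overline{\kappa_\eta}\rangle\Big).
\]
We have $P_j(\Sigma_\eta)=\im\Sigma_\eta\,\langle\kappa_\eps,f_j\kappa_\eta\rangle$, and by \eqref{eq-kappa}
\[
P_j(V_o)=|V_o-\Sigma_\eta|^2\langle f_j\kappa_\eps,Y_\eta\delta_o\rangle .
\]
We apply Lemma~\ref{lem-poly} to $(P_j)_j$, and then use \eqref{eq-tight} and the Cauchy--Schwarz inequality for the positive operator $Y_\eta$. This gives
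\[
\sum_j|\langle\kappa_\eps,f_j\kappa_\eta\rangle|^2=O\big(Z_E(E+i\eps)\big),\qquad Z_E(z)=\sum_j\|Y_\eta^{1/2}f_jG(z)\delta_o\|^2 ,
\]
where $Y_\eta$ is taken at the energy $E$. The function $Z_E$ is subharmonic in $z$, so $Z_E(E+i\eps)$ is at most its average over the disc of radius $\eps/2$ around $E+i\eps$. Since $\int_\RR Y_\eta\,dE=\pi$, we obtain
\[
\int_\RR\E Z_E(E+i\eps)\,dE\le\frac4{\eps^2}\int_{\eps/2}^{3\eps/2}\int_\RR\E\|FG(E'+i\eps')\delta_o\|^2\,dE'\,d\eps'\le8\pi I_\eps(F),
\]
where the last step is Plancherel's theorem. Markov's inequality finishes the proof.
\end{proof}

\section{The directions of escape}\label{sec-escape}

By \eqref{eq-ward} and \eqref{eq-schur},
\begin{equation}\label{eq-nu}
\nu_x(\{y\})=\frac{|\phi^y(x)|^2}{Y_\eta(x,x)}=\frac{\eta|\kappa_\eta(y)|^2}{\im\Sigma_\eta}
\end{equation}
defines a probability measure on $\Gamma\subset\Hh$, where $\kappa_\eta$ and $\Sigma_\eta$ refer to the site $x$. It describes where a wave emitted at $x$ is absorbed, and it does not depend on $V_x$. Let
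\begin{equation}
s_n=\max_{|a|=n}\nu_o(U_a),
\end{equation}
which is non-increasing in $n$.

\begin{prop}\label{prop-atoms}
For every $c>0$ we have $\lim_{n\to\infty}\limsup_{\eta\downarrow0}\MM\{s_n\ge c\}=0$.
\end{prop}

\begin{proof}
We normalize $\MM$ to be a probability measure. Suppose that the statement fails. Then there are $c>0$, $\eta_k\to0$ and $n_k\to\infty$ such that $\MM\{s_{n_k}\ge c\}\ge c$ at $\eta=\eta_k$.

\emph{Step 1: passing to a limit.} For $x\in\Gamma$ define a measure on $\Gamma\subset\Hh$ by
\[
\sigma_x(\{y\})=\eta^2\sum_{y'}|G_\eta(y,y')|^2\,1\{x\text{ lies on the }p_{h_y}\text{-path from }y'\text{ to }y\}.
\]
By translation invariance, Plancherel's theorem and \eqref{eq-ball},
\begin{equation}\label{eq-sigma}
\int_\RR\E\,\sigma_o(\Hh)\,dE=\eta^2\int_\RR\E\sum_{y'}(|y'|+1)|G_\eta(o,y')|^2\,dE\le C .
\end{equation}
The term $y'=x$ contributes the total mass $\eta Y_\eta(x,x)$ to $\sigma_x$, which tends to zero. Up to this term,
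\begin{equation}\label{eq-flow}
\sigma_x=\sum_{s\in S}1_{\{h:\,p_h(xs)=x\}}\,\sigma_{xs}.
\end{equation}

Enlarge the probability space by an independent copy $V_o'$ of $V_o$. Let $G'_\eta$ and $\sigma_x'$ be the objects obtained by replacing $V_o$ with $V_o'$. Subtracting the two versions of \eqref{eq-schur}, we get
\begin{equation}\label{eq-product}
\nu_o(\{y\})\,\nu_o(\{y'\})\le M\eta^2\big(|G_\eta(y,y')|^2+|G'_\eta(y,y')|^2\big)
\end{equation}
for all $y,y'$, where
\[
M=\frac{2|V_o-\Sigma_\eta|^2\,|V_o'-\Sigma_\eta|^2}{(\im\Sigma_\eta)^2\,|V_o-V_o'|^2}=O(1).
\]
Let $N_a=\{h:h(a)>D-|a|\}$, which is open and closed. If $y\in N_a$ and $y'\in U_a$, then $(y|y')<|a|$ by (T), so every geodesic $[y',y]$ meets $B(a,D)$. Summing \eqref{eq-product} over $y'\in U_a$ gives the inequality between measures
\begin{equation}\label{eq-dom}
\nu_o(U_a)\,1_{N_a}\nu_o\le M\sum_{x\in B(a,D)}(\sigma_x+\sigma_x').
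\end{equation}

By \eqref{eq-sigma} we may pass to a subsequence along which the variables $(\nu_x)$, $(\sigma_x)$, $(\sigma'_x)$ and $M$ converge jointly in distribution, with the weak topology for measures on $\Hh$. We keep the same notation for the limits. They have the following properties.
\begin{itemize}
\item The laws of $(\nu_x)$ and of $(\sigma_x)$ are $\Gamma$-invariant, and $(\sigma'_x)$ has the same law as $(\sigma_x)$.
\item We have $M<\infty$ and $\E\,\sigma_o(\Hh)<\infty$. The relations \eqref{eq-flow} and \eqref{eq-dom} hold exactly.
\item Each $\nu_x$ is carried by $\partial\Hh$, because the expression \eqref{eq-nu} tends to zero for fixed $y$.
\item With probability at least $c$, we have $s_n\ge c$ for all $n$.
\end{itemize}
On the last event, K\"onig's lemma gives a geodesic ray $(a_n)$ from $o$ with $\nu_o(\bigcap_nU_{a_n})\ge c$. This intersection lies in one fiber of $\pi$, so it is finite by (F2). Thus \emph{with positive probability $\nu_o$ has an atom.}

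\emph{Step 2: the support of $\nu_x$ does not depend on $x$.} Let $x'$ be a neighbor of $x$, and let $U\subset\Hh$ be open and closed. Before passing to the limit, consider the vector
\[
\big((V_x-\Sigma_\eta)\sqrt\eta\,G_\eta(x',y)\big)_{y\in U\cap\Gamma},
\]
where $\Sigma_\eta$ refers to the site $x$. By \eqref{eq-schur} it is an affine function of $V_x$, and its value at $\Sigma_\eta$ is $(\kappa_\eta(x')\sqrt\eta\,\kappa_\eta(y))_y$. Lemma~\ref{lem-poly}, \eqref{eq-tight} and \eqref{eq-neighbor} give $\nu_x(U)=O(\nu_{x'}(U))$ as $\eta\downarrow0$. So in the limit, almost surely, $\nu_{x'}(U)=0$ implies $\nu_x(U)=0$. Countably many such $U$ form a base of the topology, and hence all the $\nu_x$ have the same support.

The non-empty random closed set $F=\pi(\supp\nu_o)\subset\partial\Gamma$ therefore has a $\Gamma$-invariant law. If it were finite with positive probability, the average of its normalized counting measure on that event would be an invariant measure on $\partial\Gamma$. Hence \emph{$F$ is almost surely infinite.}

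\emph{Step 3: an atom forces $F$ to be finite.} For $h\in\partial\Hh$ let
\[
L_h=\{x:\sigma_x(\{h\})>0\},
\]
and define $L_h'$ in the same way from $(\sigma_x')$. Put $\varphi(t)=t/(1+t)$. Let each vertex $x$ send the mass $\varphi(\sigma_x(\{h\}))$ to $p_h(x)$, for every $h\in\partial\Hh$. The mass transport principle and \eqref{eq-flow} give
\[
\E\sum_h\sum_{x:\,p_h(x)=o}\varphi\big(\sigma_x(\{h\})\big)=\E\sum_h\varphi\big(\sigma_o(\{h\})\big)=\E\sum_h\varphi\Big(\sum_{x:\,p_h(x)=o}\sigma_x(\{h\})\Big).
\]
These quantities are finite, and $\varphi$ is strictly subadditive on $(0,\infty)$. So almost surely, for all $h$, every vertex has at most one $p_h$-preimage in $L_h$. By \eqref{eq-flow}, $p_h$ is then a bijection of $L_h$. Hence $L_h$ is a disjoint union of two-sided infinite geodesics, each with one end at $\pi(h)$. By (F1) there are finitely many of them. The same holds for $L_h'$.

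Now let $h$ be an atom of $\nu_o$, and let $h'\in\supp\nu_o$ with $\pi(h')\ne\pi(h)$. The ray $a_n=p_{h'}^n(o)$ converges to $\pi(h')$. We have $\nu_o(U_{a_n})>0$ for all $n$, since $U_{a_n}$ is a neighborhood of $h'$. For large $n$ we also have $h\in N_{a_n}$. Evaluating \eqref{eq-dom} on $\{h\}$ shows that $a_n$ is within $D$ of $L_h\cup L_h'$ for all large $n$. So $\pi(h')$ is an end of one of finitely many geodesics, and $F$ is finite. This contradicts Steps 1 and 2.
\end{proof}

As a first application we show that the wave leaves balls at a linear rate.

\begin{prop}\label{prop-dwell}
We have
\begin{equation}
\lim_{r\downarrow0}\ \limsup_{\eta\downarrow0}\int_\Aa\E\sum_{|x|\le r/\eta}|\phi(x)|^2\,dE=0 .
\end{equation}
\end{prop}

\begin{proof}
Fix $n$ and $R$, and let $C_0=|B(o,D)|$. Let $\Gg_o$ be the event
\[
|\Sigma_\eta|\le R,\qquad\im\Sigma_\eta\ge1/R,\qquad s_n\le1/(2C_0),
\]
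and let $\Gg_x$ be its translate to $x$. The event $\Gg_x$ does not depend on $V_x$. By \eqref{eq-mtp}, \eqref{eq-ward} and \eqref{eq-wegner},
\begin{equation}\label{eq-bad}
\int_\Aa\E\sum_x1_{\Gg_x^c}|\phi(x)|^2\,dE=\int_{\Gg_o^c}Y_\eta(o,o)\,d\MM\le\pi\|\varrho\|_\infty\,\MM(\Gg_o^c).
\end{equation}
By \eqref{eq-tight} and Proposition~\ref{prop-atoms}, the upper limit of the right hand side is as small as we like if $n$ and $R$ are large.

Let $T_x=\{y:(o|y)_x<n\}$. By (T), its complement is covered by at most $C_0$ translates to $x$ of shadows $U_a$ with $|a|=n$. So $\nu_x(T_x)\ge\frac12$ on $\Gg_x$. We now use \eqref{eq-schur} at the site $x$, and let $\E_x$ denote the average over $V_x$. On $\Gg_x$,
\[
\E_x|G_\eta(o,y)|^2\ge|\kappa_\eta(o)|^2|\kappa_\eta(y)|^2\operatorname{Var}_x\Big(\frac1{V_x-\Sigma_\eta}\Big)\ge c_R\,|\kappa_\eta(o)|^2|\kappa_\eta(y)|^2
\]
with $c_R>0$. On the same event $\eta\sum_{y\in T_x}|\kappa_\eta(y)|^2\ge1/(2R)$ and $|G_\eta(o,x)|\le R|\kappa_\eta(o)|$. Therefore
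\[
\E\big(1_{\Gg_x}|G_\eta(o,x)|^2\big)\le C_R\,\E\sum_{y\in T_x}|\phi(y)|^2 .
\]
If $y\in T_x$, then $x$ is within $n+D$ of $[o,y]$. So a given $y$ belongs to $T_x$ for at most $C_n(1+r/\eta)$ vertices $x$ with $|x|\le r/\eta$. Since $\E\|\phi\|^2\le\pi\|\varrho\|_\infty$, we get
\[
\E\sum_{|x|\le r/\eta}1_{\Gg_x}|\phi(x)|^2\le C_{n,R}\,(r+\eta).
\]
Together with \eqref{eq-bad} this proves the proposition.
\end{proof}

\section{Averages of the radial current}\label{sec-current}

For $0<\eps\le1$ let $g_\eps(\omega)=i\eps/(\omega+i\eps)$. Then
\begin{equation}
g_\eps(H-E)=i\eps\,G_\eps^*\qtx{and}\overline{g_\eps}(H-E)=-i\eps\,G_\eps .
\end{equation}
On a stationary wave of energy $E$, these two operators compute the averages of an observable over the future and over the past, on the time scale $1/\eps$. The goal of this section is the following result.

\begin{prop}\label{prop-current}
There is a non-random Borel function $v$ on $\Aa$, with $|v|\le|S|$, such that every sequence $\eta\downarrow0$ has a subsequence along which
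\begin{equation}\label{eq-current}
\lim_{\eps\downarrow0}\ \limsup_{\eta}\int_\Aa\E\,\|g_\eps(H-E)J\phi-v(E)\phi\|^2\,dE=0 .
\end{equation}
\end{prop}

The measures on $\RR$ given by
\[
\mu_\eta(B)=\int_\Aa\E\|1_B(H-E)J\phi\|^2\,dE
\]
have bounded mass and are supported in a fixed compact set. We pass to a subsequence along which they converge weakly to a measure $\mu$. For the rest of this section $\eta$ runs through this subsequence.

Let $J^y=i[H,h_y]$ be the radial current for the source $y$. For a bounded function $g$ we define vectors in $\ell^2(\Gamma)$, indexed by the source, by
\begin{equation}
\Phi_x=\big(\phi^y(x)\big)_{y\in\Gamma},\qquad\alpha_x[g]=\big((g(H-E)J^y\phi^y)(x)\big)_{y\in\Gamma}.
\end{equation}
By \eqref{eq-mtp},
\begin{equation}\label{eq-iso}
\int\|\alpha_o[g]\|^2\,d\MM=\int|g|^2\,d\mu_\eta .
\end{equation}
The functions $g_\eps$ and $\overline{g_\eps}$ are continuous, and both converge boundedly to $1_{\{0\}}$ as $\eps\downarrow0$. Hence
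\begin{gather}
\lim_{\eps\downarrow0}\ \lim_\eta\int\|\alpha_o[g_\eps]-\alpha_o[\overline{g_\eps}]\|^2\,d\MM=0,\label{eq-erg}\\
\lim_{\eps,\eps'\downarrow0}\ \lim_\eta\int\|\alpha_o[g_\eps]-\alpha_o[g_{\eps'}]\|^2\,d\MM=0 .\label{eq-cauchy}
\end{gather}
This is the mean ergodic theorem in the form we need.

We call a family $Z_{\eps,\eta}$ \emph{negligible} if $\lim_{\eps\downarrow0}\limsup_\eta\MM\{\|Z_{\eps,\eta}\|>c\}=0$ for every $c>0$. A family that is $O$ of a negligible family is negligible. For a polynomially bounded function $f$ on $\Gamma$ we put
\begin{equation}\label{eq-qf}
q_{\eps,\eta}[f]=\frac{i\eps(\eps+\eta)}{\Sigma_\eta-\overline{\Sigma_\eps}}\,\langle\kappa_\eps,f\kappa_\eta\rangle .
\end{equation}
For $\eta\le\eps$ the prefactor is $O(\eps^2)$, by \eqref{eq-tight}.

\begin{lemma}\label{lem-poles}
The family $\alpha_o[g_\eps]-\big(q_{\eps,\eta}[h_y]\,\phi^y(o)\big)_y$ is negligible.
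\end{lemma}

\begin{proof}
Write $\alpha=\alpha_o[g_\eps]$ and $\tilde\alpha=\alpha_o[\overline{g_\eps}]$. By \eqref{eq-kappa}, their components are
\[
\alpha^y=\frac{i\eps\,\langle\kappa_\eps,J^y\phi^y\rangle}{V_o-\overline{\Sigma_\eps}},\qquad\tilde\alpha^y=\frac{-i\eps\,\langle\overline{\kappa_\eps},J^y\phi^y\rangle}{V_o-\Sigma_\eps}.
\]
By \eqref{eq-schur},
\[
\phi^y=\sqrt\eta\,\widehat G_\eta\delta_y+\frac{\sqrt\eta\,\kappa_\eta(y)}{V_o-\Sigma_\eta}\,\kappa_\eta ,
\]
and $J^y$ does not depend on the potential. So there are affine functions $P$ and $\widetilde P$ with values in $\ell^2(\Gamma)$, whose coefficients do not depend on $V_o$, such that
\[
P(V_o)=(V_o-\overline{\Sigma_\eps})(V_o-\Sigma_\eta)\,\alpha,\qquad\widetilde P(V_o)=(V_o-\Sigma_\eps)(V_o-\Sigma_\eta)\,\tilde\alpha .
\]
Moreover,
\begin{equation}\label{eq-residue}
P(\Sigma_\eta)=\big(i\eps\sqrt\eta\,\kappa_\eta(y)\,\langle\kappa_\eps,J^y\kappa_\eta\rangle\big)_y .
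\end{equation}

Consider the quadratic polynomial $Q(\zeta)=(\zeta-\overline{\Sigma_\eps})\widetilde P(\zeta)-(\zeta-\Sigma_\eps)P(\zeta)$. Its value
\[
Q(V_o)=|V_o-\Sigma_\eps|^2(V_o-\Sigma_\eta)(\tilde\alpha-\alpha)
\]
is negligible by \eqref{eq-erg}. By Lemma~\ref{lem-poly}, $Q(\overline{\Sigma_\eps})=2i\im\Sigma_\eps\,P(\overline{\Sigma_\eps})$ is negligible too, and hence so is $P(\overline{\Sigma_\eps})$. Interpolating the affine function $P$ at the points $\Sigma_\eta$ and $\overline{\Sigma_\eps}$, we find
\[
\alpha=\frac1{\Sigma_\eta-\overline{\Sigma_\eps}}\left(\frac{P(\Sigma_\eta)}{V_o-\Sigma_\eta}-\frac{P(\overline{\Sigma_\eps})}{V_o-\overline{\Sigma_\eps}}\right).
\]
The second term is negligible by \eqref{eq-tight}.

It remains to evaluate the first term. Away from $o$ we have $(H-E)\kappa_\eta=i\eta\kappa_\eta$ and $(H-E)\kappa_\eps=i\eps\kappa_\eps$. Both vectors are in the domain of $|X|$ by \eqref{eq-ball}, and $h_y(o)=0$. Therefore
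\[
\langle\kappa_\eps,J^y\kappa_\eta\rangle=(\eps+\eta)\langle\kappa_\eps,h_y\kappa_\eta\rangle .
\]
We insert this in \eqref{eq-residue} and use $\phi^y(o)=\sqrt\eta\,\kappa_\eta(y)/(V_o-\Sigma_\eta)$. The first term becomes $(q_{\eps,\eta}[h_y]\phi^y(o))_y$.
\end{proof}

Next we use hyperbolicity to remove the dependence of the factor on the source.

\begin{lemma}\label{lem-source}
There is a measurable function $q$ on $\Aa\times\Omega$, independent of the chosen subsequence, such that $\alpha_o[g_\eps]-q\,\Phi_o$ is negligible. For every Borel set $B\subset\Aa$,
\begin{equation}\label{eq-qbound}
\int_B\E\big(|q|^2Y(o,o)\big)\,dE\le|S|^2\int_B\E\,Y(o,o)\,dE .
\end{equation}
\end{lemma}

\begin{proof}
Let $q_{\eps,\eta}=q_{\eps,\eta}[\,|X|\,]$, and write $Z(\theta)=\langle\kappa_\eps,\theta\kappa_\eta\rangle$. By \eqref{eq-theta}, $q_{\eps,\eta}[h_y]-q_{\eps,\eta}$ is $-2\sum_nZ(\theta^y_n)$ times the prefactor in \eqref{eq-qf}.

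Put $w_n=1+\eps^2n^2$, so that $\sum_nw_n^{-1}\le C/\eps$. By Lemma~\ref{lem-types}~(i),
\[
\sum_nw_n\sum_{\theta\in\Theta_n}\theta(x)^2\le C|x|(1+\eps^2|x|^2).
\]
Lemma~\ref{lem-overlap} and \eqref{eq-ball} now give
\[
\sum_nw_n\sum_{\theta\in\Theta_n}|Z(\theta)|^2=O(\eps^{-3}).
\]
Fix $m\ge1$. In the same way, $\sum_{n<m}\sum_{\theta\in\Theta_n}|Z(\theta)|^2=O(m\eps^{-2})$. By Lemma~\ref{lem-types}~(ii), we have $\nu_o\{y:\theta_n^y=\theta\}\le Cs_m$ for all $n\ge m$ and $\theta\in\Theta_n$. We split the sum over $n$ at $m$ and apply the Cauchy--Schwarz inequality to each part. This yields
\begin{align*}
\sum_y\nu_o(\{y\})\Big|\sum_nZ(\theta_n^y)\Big|^2
&\le2m\sum_{n<m}\sum_{\theta\in\Theta_n}|Z(\theta)|^2+\frac{Cs_m}{\eps}\sum_{n\ge m}w_n\sum_{\theta\in\Theta_n}|Z(\theta)|^2\\
&=O\big(m^2\eps^{-2}+s_m\eps^{-4}\big),
\end{align*}
uniformly in $m$. Since $|\phi^y(o)|^2=Y_\eta(o,o)\nu_o(\{y\})$, we get for $\eta\le\eps$
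\[
\sum_y\big|q_{\eps,\eta}[h_y]-q_{\eps,\eta}\big|^2|\phi^y(o)|^2=O\big(m^2\eps^2+s_m\big).
\]
As $m$ is arbitrary, Proposition~\ref{prop-atoms} shows that the left hand side is negligible. By Lemma~\ref{lem-poles}, $\alpha_o[g_\eps]-q_{\eps,\eta}\Phi_o$ is negligible.

For fixed $\eps$, the functions $q_{\eps,\eta}$ converge in measure as $\eta\downarrow0$, without passing to a subsequence. Indeed, $q_{\eps,\eta}[\,|X|1_{|X|\le R}]$ converges almost everywhere. By Lemma~\ref{lem-overlap}, the remainder is small in measure for large $R$, uniformly in $\eta$. Call the limit $q_\eps$.

We have $\|\Phi_o\|^2=Y_\eta(o,o)\to Y(o,o)>0$. So \eqref{eq-cauchy} shows that $q_\eps$ is Cauchy in measure as $\eps\downarrow0$, and we let $q$ be its limit. Then $\alpha_o[g_\eps]-q\Phi_o$ is negligible.

Finally, \eqref{eq-mtp} gives $\E\|\alpha_o[g_\eps]\|^2\le|S|^2\,\E Y_\eta(o,o)$. Fatou's lemma and the uniform integrability of $Y_\eta(o,o)$ yield \eqref{eq-qbound}.
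\end{proof}

\begin{lemma}\label{lem-const}
There is a non-random function $v$ on $\Aa$ such that $q=v(E)$ holds $\MM$-almost everywhere.
\end{lemma}

\begin{proof}
Let $q_x$ be the translate of $q$ to the site $x$, so that $\alpha_x[g_\eps]-q_x\Phi_x$ is negligible. Since $|\omega g_\eps(\omega)|\le\eps$, equation \eqref{eq-iso} shows that the finite sum $\sum_x(H-E)_{ox}\,\alpha_x[g_\eps]$ is negligible. We take its inner product with $\Phi_{x'}$ and use \eqref{eq-ward}. After translation we obtain, $\MM$-almost everywhere,
\begin{equation}\label{eq-eigen}
\sum_x(H-E)_{ax}\,q_x\,Y(x,x')=0\qtx{for all}a,x'\in\Gamma .
\end{equation}

Let $g$ be a bounded real non-random function on $\Aa$, and define the random kernel
\[
T(x,x')=\frac1\pi\int_\Aa g\,q_x\,Y(x,x')\,dE .
\]
We claim that $T$ is symmetric. On $\Aa$ the spectral measures of $H$ are $\frac1\pi Y(x,x')\,dE$. Hence $T(o,\cdot)=(gq_o1_\Aa)(H)\delta_o$. By \eqref{eq-mtp} and \eqref{eq-qbound},
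\[
\E\sum_x|T(x,o)|^2=\E\sum_x|T(o,x)|^2=K,\qquad K:=\frac1\pi\,\E\int_\Aa g^2|q_o|^2Y(o,o)\,dE<\infty .
\]
In particular $u=T(\cdot,o)$ is in $\ell^2(\Gamma)$ almost surely. By \eqref{eq-eigen}, for every polynomial $p$,
\[
\langle\delta_o,p(H)u\rangle=\frac1\pi\int_\Aa p\,g\,q_o\,Y(o,o)\,dE .
\]
This identifies the spectral measure of the pair $(\delta_o,u)$. It follows that
\[
\E\sum_x\overline{T(o,x)}\,T(x,o)=\E\big\langle(gq_o1_\Aa)(H)\delta_o,u\big\rangle=K .
\]
Thus $\E\sum_x|T(o,x)-T(x,o)|^2=0$, which proves the claim.

Since $g$ is arbitrary and $Y$ is symmetric, $(q_o-q_x)Y(o,x)=0$ almost everywhere. By \eqref{eq-neighbor}, $q_o=q_s$ for all $s\in S$. So for almost every $E$ the random variable $q$ is translation invariant, and by ergodicity it is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-current}]
By \eqref{eq-qbound} we may assume that $|v|\le|S|$. By \eqref{eq-mtp}, the integral in \eqref{eq-current} equals $\int\|\alpha_o[g_\eps]-v\Phi_o\|^2\,d\MM$. The integrand is negligible by Lemmas~\ref{lem-source} and~\ref{lem-const}, so only uniform integrability has to be checked.

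For $\|\Phi_o\|^2=Y_\eta(o,o)$ we already know it. Given $c>0$, use \eqref{eq-cauchy}, \eqref{eq-iso} and the Weierstrass theorem to find a polynomial $p$ with
\[
\limsup_{\eps\downarrow0}\ \limsup_\eta\int\|\alpha_o[g_\eps]-\alpha_o[p]\|^2\,d\MM\le c .
\]
The operator $p(H-E)J^y$ has bounded entries and finite range. Hence $\|\alpha_o[p]\|^2\le C\sum_{|x|\le R}Y_\eta(x,x)$ for some $C$ and $R$, and the right hand side is uniformly integrable. Since $c$ is arbitrary, \eqref{eq-current} follows.
\end{proof}

\section{The proof of Theorem~\ref{th-green}}\label{sec-proof}

Let $v$ be the function of Proposition~\ref{prop-current}, extended by zero outside $\Aa$. (If $\Aa$ has measure zero, we take $\Aa=\emptyset$.) Since $|X|\delta_o=0$, we have the identities
\begin{equation}\label{eq-comm}
G_\eta J\phi=i|X|\phi\qtx{and}\langle\phi,J\phi\rangle=2\eta\,\langle\phi,|X|\phi\rangle .
\end{equation}
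We also have $\|(H-E)\phi\|\le\sqrt\eta$ and $|1-g_\eps(\omega)|\le|\omega|/\eps$. Hence
\begin{equation}\label{eq-stat}
\|(1-g_\eps(H-E))\phi\|\le\sqrt\eta/\eps ,
\end{equation}
and the same bound holds with $\overline{g_\eps}$ in place of $g_\eps$.

It remains to treat the energies outside $\Aa$. For these we use the following estimate of Minami \cite[Lemma 2]{M}. If $x\ne x'$, and $Y_\eta^{x,x'}$ denotes the $2\times2$ restriction of $Y_\eta$ to $\{x,x'\}$, then
\begin{equation}\label{eq-minami}
\E\det Y_\eta^{x,x'}\le\pi^2\|\varrho\|_\infty^2 .
\end{equation}

\begin{lemma}\label{lem-singular}
We have $\ \lim_{\eta\downarrow0}\ \eta^2\int_{\RR\setminus\Aa}\E\,\||X|\phi\|^2\,dE=0$.
\end{lemma}

\begin{proof}
Let $I$ be a bounded interval that contains the $1$-neighborhood of the spectrum. By \eqref{eq-comm}, $\||X|\phi\|\le C\sqrt\eta\,(1+E^2)^{-1}$ outside $I$, so these energies do not contribute. Put
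\[
M_p=\int_{I\setminus\Aa}\E\sum_x(\eta|x|)^p|\phi(x)|^2\,dE .
\]
By Plancherel's theorem and \eqref{eq-ball}, $M_3$ is bounded. Since $M_2^2\le M_1M_3$, it suffices to show that $M_1\to0$.

By \eqref{eq-comm} and \eqref{eq-mtp},
\[
2\eta\,\E\langle\phi,|X|\phi\rangle=\E\langle\phi,J\phi\rangle\le\sum_{s\in S}\E\sum_y\big|\im\big(\overline{\phi^y(o)}\,\phi^y(s)\big)\big| .
\]
Write $(\phi^y(o),\phi^y(s))^\top=a_y+ib_y$ with $a_y,b_y\in\RR^2$. By \eqref{eq-ward},
\[
Y_\eta^{o,s}=\sum_y(a_ya_y^\top+b_yb_y^\top).
\]
The $y$-th summand has determinant $|\im(\overline{\phi^y(o)}\phi^y(s))|^2$. By Minkowski's inequality, the square root of the determinant is superadditive on non-negative $2\times2$ matrices. Hence
\[
2M_1\le\sum_{s\in S}\int_{I\setminus\Aa}\E\sqrt{\det Y_\eta^{o,s}}\;dE .
\]
The square root tends to zero almost everywhere by \eqref{eq-A}, and it is bounded in $L^2$ by \eqref{eq-minami}. So $M_1\to0$.
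\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-green}]
By Lemma~\ref{lem-singular}, the energies outside $\Aa$ do not contribute to \eqref{eq-green}. Let $E\in\Aa$ and $\eta\le\eps$. Then $\eta/|\omega-i\eta|\le|g_\eps(\omega)|$ for all real $\omega$. Using \eqref{eq-comm} and \eqref{eq-stat}, we get
\begin{align*}
\eta^{3/2}\big\|\big(|X|+iv(E)G_\eta\big)G_\eta\delta_o\big\|&=\eta\,\|G_\eta(J-v(E))\phi\|\\
&\le\|g_\eps(H-E)J\phi-v(E)\phi\|+|S|\sqrt\eta/\eps .
\end{align*}
By Proposition~\ref{prop-current}, every sequence $\eta\downarrow0$ has a subsequence along which \eqref{eq-green} holds, always with the same function $v$. This proves \eqref{eq-green}.

It remains to show that $v$ is real and strictly positive almost everywhere on $\Aa$. Let $B\subset\Aa$ be a Borel set of positive measure, and put
\[
m_B=\int_B\E\,Y(o,o)\,dE=\lim_{\eta\downarrow0}\int_B\E\|\phi\|^2\,dE>0 .
\]
By \eqref{eq-stat}, $\langle\phi,J\phi\rangle$ differs from $\langle\phi,g_\eps(H-E)J\phi\rangle$ by at most $|S|\,\|\phi\|\sqrt\eta/\eps$. So \eqref{eq-comm} and Proposition~\ref{prop-current} give
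\begin{equation}\label{eq-speed}
\int_Bv(E)\,\E\,Y(o,o)\,dE=\lim_{\eta\downarrow0}\ 2\eta\int_B\E\sum_x|x|\,|\phi(x)|^2\,dE .
\end{equation}
By Proposition~\ref{prop-dwell} there is $r>0$ such that, for all small $\eta$,
\[
\int_B\E\sum_{|x|>r/\eta}|\phi(x)|^2\,dE\ge\tfrac12m_B .
\]
The right hand side of \eqref{eq-speed} is then at least $r\,m_B>0$. Since $B$ is arbitrary, $v>0$ almost everywhere on $\Aa$. After a change on a set of measure zero, $v>0$ everywhere on $\Aa$.
\end{proof}

\end{document}
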